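\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\Jul}{\mathcal J}
\newcommand{\Esc}{\mathcal I}
\newcommand{\Sp}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\Bif}{\operatorname{Bif}}
\newcommand{\hyp}{\dim_{\mathrm{hyp}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\head}[1]{\bigskip\noindent\emph{#1.}}

\begin{document}
\title{Hausdorff dimension of bifurcation loci of meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
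\maketitle

\begin{abstract}
We prove that in every natural family of transcendental entire or meromorphic functions with finitely many singular values, the bifurcation locus is empty or has full Hausdorff dimension. For a generic bifurcation parameter the Julia set has dimension two. In one-parameter families for which $\infty$ is not an asymptotic value, we also find the exact dimension of the set of parameters at which a singular value escapes.

\medskip
\emph{Mathematics Subject Classification}: 37F10 (primary), 37F35, 37F46, 30D05 (secondary).

\medskip
\emph{Keywords}: Meromorphic functions, bifurcation locus, asymptotic values, Hausdorff dimension, escaping parameters.
\end{abstract}

\section{Introduction and main results}

Let $f:\C\to\hC$ be a transcendental meromorphic function, possibly entire. We write $\Jul(f)$ for its Julia set and $\Esc(f)$ for its escaping set, which consists of the points whose orbit is defined for all times and tends to $\infty$; see \cite{Be93} for background. Throughout, $f$ belongs to the \emph{Speiser class} $\Sp$. This means that the set $S(f)\subset\hC$ of its critical and asymptotic values is finite.

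A \emph{natural family} over a connected complex manifold $M$ is a holomorphic family of meromorphic functions
$$f_\lambda=\varphi_\lambda\circ f\circ\psi_\lambda^{-1},\qquad \lambda\in M,$$
where $\varphi_\lambda$ and $\psi_\lambda$ are quasiconformal homeomorphisms of $\hC$ depending holomorphically on $\lambda$, and $\psi_\lambda(\infty)=\infty$. For $v\in S(f)$ put $v(\lambda)=\varphi_\lambda(v)$ and $\xi_n(\lambda)=f_\lambda^n(v(\lambda))$. We call $v$ \emph{passive} at $\lambda_0$ if, near $\lambda_0$, either some $\xi_n$ is identically $\infty$, or all $\xi_n$ are defined and form a normal family. Otherwise $v$ is \emph{active}. The \emph{bifurcation locus} $\Bif$ is the closed set of parameters at which some singular value is active. Its complement is the set where the Julia set moves holomorphically; see Eremenko and Lyubich \cite{EL} for entire functions and Astorg, Benini and Fagella \cite{ABF} in general.

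Shishikura \cite{Sh} proved that the boundary of the Mandelbrot set has Hausdorff dimension two, and that the Julia set has dimension two for a generic parameter on this boundary. Tan Lei \cite{Tan} and McMullen \cite{Mc00} extended his results to all families of rational maps. McMullen's proof finds small Mandelbrot sets by following an active critical point. A transcendental function need not have critical points, so this method does not reach every natural family.

For the exponential family, Qiu \cite{Qiu} obtained dimension two from the \emph{escaping parameters}
$$\E_v=\{\lambda\in M:\ v(\lambda)\in\Esc(f_\lambda)\}.$$
Escaping sets in $\Sp$ can, however, be small. Cui \cite{Cui} showed that $\dim\Esc(f)=(m+2)/(m+4)$ if $f$ is a \emph{Nevanlinna function}, that is, its Schwarzian derivative is a polynomial, say of degree $m$, and if $\infty$ is not an asymptotic value. See \cite{BK,MU,AC} for other meromorphic functions and \cite{AB,FS} for entire ones. In the parameter plane, Ga{\l}\k{a}zka \cite{Ga} and Ga{\l}\k{a}zka and Kotus \cite{GK16,GK18} proved the lower bound $\dim\E_v\ge\dim\Esc(f)$ for certain families of elliptic and simply periodic functions. This bound is less than two.

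\medskip
Our main result is that the theorems of Shishikura, Tan Lei and McMullen hold in every natural family, with no assumption on the order of growth, the poles or the type of the singular values. We denote by $\hyp f$ the \emph{hyperbolic dimension}, the supremum of the dimensions of the hyperbolic sets of $f$. Thus $\hyp f\le\dim\Jul(f)$.

\begin{theorem}\label{main}
Let $(f_\lambda)_{\lambda\in M}$ be a natural family in $\Sp$. Then
$$\dim(\Bif\cap V)=2\dim_{\C}M$$
for every open set $V\subset M$ that meets $\Bif$. Moreover,
$$\hyp f_\lambda=\dim\Jul(f_\lambda)=2$$
for all $\lambda$ in a dense $G_\delta$ subset of $\Bif$.
\end{theorem}

Albrecht and Bishop \cite{AB} constructed entire functions in $\Sp$ whose Julia sets have dimension arbitrarily close to one. By analogy with Shishikura's theorem, they asked whether the supremum of the dimension over the parameter space of a Speiser function is always two. The answer is yes, and an affine change of variable is enough to attain the supremum.

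\begin{theorem}\label{affine}
For every $f\in\Sp$ there are $a\ne0$ and $b\in\C$ such that $z\mapsto f(az+b)$ has hyperbolic dimension two.
\end{theorem}

The next result shows that the escaping parameters alone cannot account for Theorem \ref{main}. Here $\dim_x A$ is the infimum of $\dim(A\cap U)$ over all neighbourhoods $U$ of $x$.

\begin{theorem}\label{escape}
Let $(f_\lambda)$ be a natural family in $\Sp$ over a Riemann surface, with $\varphi_\lambda(\infty)=\infty$, and suppose that $\infty$ is not an asymptotic value. Let $v$ be a singular value that is active at some parameter. Then $v$ is active at every point of $\E_v$, and
$$\dim_{\lambda}\E_v=\dim\Esc(f_{\lambda})$$
whenever $v$ is active at $\lambda$. In particular, $\dim\E_v$ is the supremum of $\dim\Esc(f_\lambda)$ over these $\lambda$.
\end{theorem}

\begin{remark}
Let $f\in\Sp$ and suppose that $\infty$ is not an asymptotic value. In the family $\lambda f$, $\lambda\neq0$, every singular value $v\ne0,\infty$ is active somewhere, because $\xi_1(\lambda)=\lambda f(\lambda v)$ has poles. For a Nevanlinna function, Theorems \ref{main} and \ref{escape} together with \cite{Cui} therefore give
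$$\dim\E_v=\frac{m+2}{m+4},\qquad \dim\Bif=2.$$
For an elliptic function whose poles have maximal multiplicity $q$, we have $\dim\Esc(\lambda f)=2q/(q+1)$ by \cite{GK16}, and so $\dim\E_v=2q/(q+1)$. Thus the lower bound in \cite{GK16} is an equality, and the additional assumptions made there are not needed.
\end{remark}

\begin{remark}
The proof of Theorem \ref{main} shows that full dimension is already carried by the parameters at which an active singular value is mapped into a hyperbolic set. It gives no information on the Lebesgue measure of $\Bif$.
\end{remark}

Our argument has a parallel in \cite{Cui}. There the Liouville transformation provides a coordinate in which the function is essentially an exponential, while the derivative of the coordinate change grows only like a power. We use a similar difference in growth in the logarithmic coordinate at an asymptotic value. A point at depth $x$ in the tract is mapped to within $e^{-x}$ of the asymptotic value, but it can be reached from a bounded region with an expansion that is only polynomial in $x$. A long stay near a repelling cycle makes up the difference. The resulting return maps converge to the exponential family, where large hyperbolic sets can be found by counting inverse branches, as is done for escaping sets in \cite{Cui}.

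This treatment of asymptotic values is the main new step, and it does not use parabolic implosion. The rescaling scheme is modelled on \cite{Mc00}. For critical values we follow that paper and rely on Shishikura's theorem. The passage from hyperbolic sets to parameters is due to Shishikura \cite{Sh}.

\medskip
\noindent\emph{Notations.} We write $\dim$ for Hausdorff dimension, $\chi$ for spherical distance, $D(z,r)$ for a Euclidean disk, and $\D=D(0,1)$. An equation between holomorphic functions of $\lambda$ holds \emph{non-persistently} at $\lambda_1$ if it holds at $\lambda_1$ but on no neighbourhood of $\lambda_1$. The letter $C$ denotes positive constants that may change from line to line.

\section{Preliminaries}

When $0$ is a base parameter we may assume that $\varphi_0=\psi_0=\mathrm{id}$ and $f=f_0$. The map $(\lambda,z)\mapsto(\lambda,f_\lambda(z))$ is topologically equivalent to $\mathrm{id}\times f$. Hence it is a holomorphic covering over
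$$\{(\lambda,w):\ w\notin S(f_\lambda)\}.$$
We refer to this as the \emph{covering property}. The critical points $\psi_\lambda(c)$ move holomorphically and keep their multiplicities.

\head{Holomorphic motions}
Let $h_\lambda$, $\lambda\in\D$, be a holomorphic motion of a set $X$, with $h_0=\mathrm{id}$. The functions $\lambda\mapsto h_\lambda(z)$ have disjoint graphs, so they form a normal family. Marty's theorem gives
\begin{equation}\label{lip}
\chi(h_\lambda(z),z)\le C|\lambda|\qquad\text{for } z\in X,\ |\lambda|\le\tfrac12 .
\end{equation}
The motion extends to $\hC$, and the Beltrami coefficient $\mu_\lambda$ of the extension is holomorphic in $\lambda$, with $\|\mu_\lambda\|_\infty\le|\lambda|$; see \cite{BR,Sl}. A $K$-quasiconformal map and its inverse are locally H\"older continuous with exponent $1/K$. Thus they change dimension by a factor of at most $K$.

If $0\le t<\dim X$, then $\dim_xX\ge t$ for infinitely many $x\in X$. Indeed, the points with $\dim_xX<t$ form a set of dimension at most $t$.

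The lower bound in the following lemma is essentially \cite[Lemma 3.2]{Sh}. The computation in the proof goes back to Douady and Hubbard \cite{DH}.

\begin{lemma}\label{transfer}
Let $h_\lambda$ be a holomorphic motion of $X\subset\C$ in $\C$ as above. Let $0<r<1$ and $K=(1+r)/(1-r)$. Let $\xi$ be holomorphic in a domain $\Omega\subset D(0,r)$, and assume that $\xi(\lambda)\not\equiv h_\lambda(x)$ for every $x\in X$. Put $E=\{\lambda\in\Omega:\xi(\lambda)\in h_\lambda(X)\}$. Then $\dim E\le K\dim X$. If $\xi(\lambda_1)=h_{\lambda_1}(x)$ for some $\lambda_1\in\Omega$ and $x\in X$, then $\dim E\ge K^{-1}\dim_xX$.
\end{lemma}

\begin{proof}
Extend the motion so that it fixes $\infty$, and put $\Gamma(\lambda)=h_\lambda^{-1}(\xi(\lambda))$. Then $E=\Gamma^{-1}(X)$. If the motion is smooth, differentiating $h_\lambda(\Gamma(\lambda))=\xi(\lambda)$ with respect to $\bar\lambda$ gives
$$\Gamma_{\bar\lambda}=-\mu_\lambda(\Gamma)\,\overline{\Gamma_\lambda}.$$
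Hence $\Gamma$ is $K$-quasiregular. In general, truncating and mollifying $\mu_\lambda$ in the variable $z$ gives smooth holomorphic motions that converge locally uniformly to $h_\lambda$, so the conclusion persists.

If $\Gamma$ is constant, then $E$ is empty by hypothesis. Otherwise $\Gamma$ is open, and it is locally $K$-quasiconformal outside a discrete set. Both estimates follow.
\end{proof}

Note that the hypothesis on $\xi$ is satisfied as soon as one equation $\xi(\lambda)=h_\lambda(x)$ holds non-persistently at some point of $\Omega$.

\head{Hyperbolic sets}
Let $g$ be holomorphic near a compact set $X\subset\C$. We call $X$ \emph{hyperbolic} if $g(X)\subset X$ and $|(g^n)'|\ge2$ on $X$ for some $n$. Such sets are stable: for every holomorphic family of maps sufficiently close to $g$ on a fixed neighbourhood of $X$, the set $X$ moves holomorphically through uniformly hyperbolic sets, and the motion conjugates the dynamics. See \cite[Section 1]{Sh}; the argument is local.

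Suppose that $g_j\to g$ uniformly near $X$. Applying stability to the families $g+t(g_j-g)$, on disks in $t$ whose radii tend to $\infty$, we see that $g_j$ has hyperbolic sets whose dimensions tend to $\dim X$. In particular, $\hyp f_\lambda$ is lower semicontinuous. Also, if $X$ is hyperbolic for $f^N$, then $X\cup\dots\cup f^{N-1}(X)$ is hyperbolic for $f$.

\head{Singular orbits}
Over a connected one-dimensional parameter space, the domain of $\xi_n$ is either empty or obtained by removing a discrete set $n$ times. In the second case it is open, dense and connected, so the identity theorem applies to $\xi_n$.

The next lemma is standard for rational maps. The case involving poles is a form of the shooting lemma of \cite{ABF}.

\begin{lemma}\label{hit}
\emph{(a)} Let $v$ be active at some point of a ball $V\subset M$. Let $x_1,x_2,x_3:V\to\C$ be holomorphic functions with disjoint graphs and with $x_i(\lambda)\notin S(f_\lambda)$. Suppose that the functions $\lambda\mapsto f_\lambda^k(x_i(\lambda))$, $k\ge0$, are defined and form a normal family in $V$. Then some equation $\xi_n=x_i$ holds non-persistently at a point of $V$.

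\emph{(b)} Let $h_\lambda$ be the motion of a hyperbolic set $X$ near $\lambda_1$, and let $x\in X$. If $\xi_n(\lambda)=h_\lambda(x)$ holds non-persistently at $\lambda_1$, then $v$ is active at $\lambda_1$.
\end{lemma}

\begin{proof}
(a) Suppose first that no $\xi_n$ takes the value $\infty$ in $V$. By Montel's theorem, some $\xi_n-x_i$ has a zero. It cannot vanish identically, since then $v$ would be passive.

Otherwise let $n$ be the first index for which $\xi_n$ takes the value $\infty$ in $V$. Then $\xi_n\not\equiv\infty$. By the covering property, the preimages of $x_1(\lambda)$ under $f_\lambda$ form a sequence of holomorphic functions $y_j:V\to\C$ with disjoint graphs. They form a normal family and tend to $\infty$ pointwise, hence locally uniformly. By Hurwitz's theorem, $\xi_n=y_j$ has a solution for large $j$, and clearly $\xi_n\not\equiv y_j$. Since $f_\lambda$ is injective near $y_j(\lambda)$, the equation $\xi_{n+1}=x_1$ holds non-persistently at this solution.

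(b) If $v$ were passive, equicontinuity would keep the orbits of $\xi_n(\lambda)$ and $h_\lambda(x)$ arbitrarily close for all times when $\lambda$ is near $\lambda_1$. By uniform expansion, the two points would coincide.
\end{proof}

\begin{lemma}\label{simple}
Let $U$ be an open set meeting $\Jul(f)$, and let $z\in\C\setminus S(f)$. Then $f^l(\zeta)=z$ and $(f^l)'(\zeta)\ne0$ for some $\zeta\in U$ and $l\ge1$.
\end{lemma}

\begin{proof}
The point $z$ has infinitely many preimages, and all of them are simple. If some iterate has a pole in $U$, it takes every large value simply near this pole, and we are done. Otherwise the iterates form a non-normal family in $U$. A family of meromorphic functions with no simple points over five fixed values is normal \cite{Be98}. Hence one of any five preimages of $z$ is taken simply in $U$ by some iterate.
\end{proof}

\head{The Liouville coordinate}
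For a Nevanlinna function with Schwarzian derivative $2p$, the coordinate used in \cite{Cui} is $Z=\int p^{1/2}\,dz$. In it the function is asymptotically a M\"obius image of $e^{2iZ}$, and $dZ/dz$ behaves like a power of $Z$. For a general $f\in\Sp$, the logarithmic change of variable \cite{EL} provides a substitute, and Koebe's theorems replace the asymptotic formula for $dZ/dz$.

Let $v\in\C$ be an asymptotic value of $f$. Since $v$ is isolated in $S(f)$, there is a univalent function $\Phi$ on a half-plane $\re Z>x_0$ such that
$$f(\Phi(Z))=v+e^{-Z},$$
and $\Phi(Z)\to\infty$ as $\re Z\to\infty$. We may assume that $\Phi$ omits $0$. For large $\re Z$, Koebe's one-quarter and distortion theorems give
\begin{equation}\label{koebe1}
\left|\frac{\Phi'(Z)}{\Phi(Z)}\right|\le\frac{C}{\re Z},
\end{equation}
and, if also $|\im Z|\le2\pi$,
\begin{equation}\label{koebe2}
|\Phi(Z)|\le C|Z|^2,\qquad |\Phi'(Z)|\ge\frac1{C|Z|^3}.
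\end{equation}
The following lemma says that points deep in the tract can be reached from a compact set with polynomial expansion.

\begin{lemma}\label{access}
Let $(f_\lambda)_{\lambda\in\D}$ be a natural family, and let $v\in\C$ be an asymptotic value of $f=f_0$. There is a compact set $\Sigma\subset\C\setminus S(f)$ with the following property. For every large $x$ there are an integer $m\ge1$, a point $z(x)\in\Sigma$ and a holomorphic function $T_\lambda(u)$ of
$$|\lambda|<e^{-\sqrt x},\qquad |u|<\sqrt x,$$
injective in $u$, such that
\begin{equation}\label{model}
f_\lambda^m(T_\lambda(u))=v(\lambda)+e^{u-x},\qquad |T_0'(0)|\ge x^{-16}.
\end{equation}
Moreover, $T_\lambda(u)-z(x)\to0$ and $T_\lambda'(0)/T_0'(0)\to1$ uniformly as $x\to\infty$.
\end{lemma}

\begin{proof}
We first find $\Sigma$ and $R\ge4$ such that, for $|z|\ge R$, there is a branch $G$ of $f^{-1}$ on $D(z,|z|/2)$ with the following properties. The point $z'=G(z)$ lies in $\Sigma$ or satisfies $|z'|\ge R$, and
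\begin{equation}\label{branch}
|z'|\le|z|^{1/2},\qquad |z|^{-3}\le|G'|\le\frac{1+|z'|}{4|z|}\le1\quad\text{on }D(z,|z|/2).
\end{equation}

If $\infty$ is not an asymptotic value, then $f$ has infinitely many poles. Choose a pole $b\notin S(f)$, say of multiplicity $k$, and let $\Sigma$ be a small closed disk about $b$. Take a branch $G$ with values near $b$. Then $|G'|$ is comparable to $|z|^{-1-1/k}$, and \eqref{branch} follows.

If $\infty$ is an asymptotic value, there is a univalent function $\Psi$ on a right half-plane with $f\circ\Psi=\exp$. It tends to $\infty$ with $\re Z$ and satisfies \eqref{koebe1} and \eqref{koebe2}. Put $G=\Psi\circ\log$, with $|\im\log|\le2\pi$. Then \eqref{branch} holds for large $|z|$, and $z'\to\infty$ as $z\to\infty$. We take $\Sigma=\{R_0\le|z|\le R\}$, where $R_0$ exceeds the moduli of the finite singular values and $R$ is sufficiently large.

Now put $z_0=\Phi(x)$ and $z_{i+1}=G_i(z_i)$, where $G_i$ is the branch just chosen for $z_i$. Stop at the first $\nu\ge1$ with $z_\nu\in\Sigma$. By \eqref{koebe2} and \eqref{branch}, for large $x$,
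$$\nu\le\log x,\qquad \prod_{i<\nu}|z_i|\le|z_0|^2\le Cx^4.$$
By \eqref{koebe1}, the function $\Phi$ maps $D(x,\sqrt x)$ into $D(z_0,\eta|z_0|)$, where $\eta=C/\sqrt x$. By \eqref{branch}, the successive images lie in $D(z_i,\eta|z_i|)$ for $i<\nu$, and the last one lies in $D(z_\nu,\eta(1+|z_\nu|))$. Hence
$$T_0(u)=G_{\nu-1}\circ\dots\circ G_0\circ\Phi(x-u)$$
is defined for $|u|<\sqrt x$, and $|T_0'(0)|\ge x^{-15}/C\ge x^{-16}$. We set $z(x)=z_\nu$ and $m=\nu+1$.

It remains to vary $\lambda$. After increasing $x_0$, the covering property extends $\Phi$ to a holomorphic function $\Phi_\lambda(Z)$, for $\lambda$ in a fixed disk about $0$ and $\re Z>x_0$, with
$$f_\lambda(\Phi_\lambda(Z))=v(\lambda)+e^{-Z}.$$
Each $\Phi_\lambda$ is injective. Otherwise, uniqueness of lifts would give $\Phi_\lambda(Z+2\pi ik)\equiv\Phi_\lambda(Z)$ for some integer $k\ne0$ and all $\lambda$, including $\lambda=0$. Thus $\Phi_\lambda\circ\Phi^{-1}$ is a holomorphic motion.

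Put $G_{i,\lambda}=\psi_\lambda\circ G_i\circ\varphi_\lambda^{-1}$. Where defined, this is a branch of $f_\lambda^{-1}$ that is continuous, and therefore holomorphic, in both variables. All points considered have modulus at most $x^3$. By \eqref{lip}, for $|\lambda|<e^{-\sqrt x}$ the maps $\Phi_\lambda\circ\Phi^{-1}$, $\psi_\lambda$ and $\varphi_\lambda^{-1}$ move such points by a Euclidean distance of at most $x^7|\lambda|$. Since $|G_i'|\le1$, induction shows that
$$T_\lambda(u)=G_{\nu-1,\lambda}\circ\dots\circ G_{0,\lambda}\circ\Phi_\lambda(x-u)$$
is defined and that
$$|T_\lambda(u)-T_0(u)|\le(2\nu+1)x^7|\lambda|\le x^8e^{-\sqrt x}.$$
The function $T_\lambda$ is injective and satisfies \eqref{model}. The remaining assertions follow from the last inequality and Cauchy's estimate.
\end{proof}

\section{The dimension of the bifurcation locus}

We first produce bifurcation parameters with hyperbolic sets of dimension close to two. We then carry these sets over to the parameter space.

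\head{The model families}
Let $\beta\ne0$, and let $P(u)=u^d$ with $d\ge2$ or $P(u)=e^{du}$ with $d\ge1$. Put
$$P_\kappa(u)=\kappa+\beta P(u),\qquad\kappa\in\C.$$

\begin{lemma}\label{models}
For every $\varepsilon>0$ there is $\kappa_0$ such that $\hyp P_{\kappa_0}>2-\varepsilon$ and such that, non-persistently at $\kappa_0$, an iterate of $P_\kappa$ maps $\kappa$ to a repelling periodic point.
\end{lemma}

\begin{proof}
In the first case the family is affinely conjugate to $z^d+c$. The bifurcation locus of this family contains parameters of hyperbolic dimension greater than $2-\varepsilon$. This is Shishikura's theorem \cite{Sh}; for $d>2$ see also \cite{Tan} and \cite[Section 5]{Mc00}. Lower semicontinuity and Montel's theorem give $\kappa_0$.

In the second case, $z=d(u-\kappa)$ conjugates $P_\kappa$ to $\Lambda e^z$, where $\Lambda=d\beta e^{d\kappa}$ can be any non-zero number. We take $\Lambda=iL$ with $L\in2\pi\mathbb N$ large, and write $E(z)=iLe^z$. Then $E(0)=iL$ is a repelling fixed point. This relation is non-persistent, because $e^\Lambda\not\equiv1$. In the rest of the proof the constants do not depend on $L$.

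Put
$$\ell(z)=\Log\frac z{iL}\quad\text{on }Q'=D(-L,3L/4),\qquad \tau(w)=\Log\Bigl(1+\frac w{iL}\Bigr)\quad\text{on }D(0,4).$$
On $Q'$ we have $|\ell|<3$ and $\im\ell>1/2$. Moreover, $E\circ\ell=\mathrm{id}$ and $E^2\circ\tau=E$. Since $\tau(w)=(iL)^{-1}w\exp O(|w|/L)$, we have
$$\tau^n(w)=(iL)^{-n}we^{\epsilon_n(w)},\qquad |\epsilon_n|\le C/L,$$
uniformly in $n\ge0$. For $n\ge0$ and $j\in\mathbb Z$ define
$$\omega_{n,j}=-(n+1)\Bigl(\log L+\frac{\pi i}2\Bigr)+4\pi ij,\qquad g_{n,j}=\omega_{n,j}+\Log\ell+\epsilon_n\circ\ell .$$
Then $E\circ g_{n,j}=\tau^n\circ\ell$, so $g_{n,j}$ is a branch of the inverse of $E^{n+2}$ on $Q'$. Furthermore,
$$g_{n,j}(Q')\subset D(\omega_{n,j},4),\qquad \frac1{CL}\le|g_{n,j}'|\le\frac CL .$$

The disks $D(\omega_{n,j},4)$ are disjoint. We keep the branches with $\omega_{n,j}\in D(-L,L/4)$, of which there are at least $L^2/(C\log L)$. They map $Q=\overline{D(-L,L/2)}$ to disjoint subsets of $Q$ of total density at least $1/(C\log L)$. All their compositions are univalent on $Q'$. By Koebe's theorem, a density bound of the same form holds for each generation of images inside each set of the preceding generation. The sets of generation $k$ have diameter at most $L(C/L)^k$.

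McMullen's lemma \cite{Mc87} says that a nested construction with densities at least $\Delta$ and diameters $O(q^k)$ has a limit set of dimension at least $2-\log\Delta/\log q$. Hence our limit set $X$ satisfies
$$\dim X\ge2-\frac{\log(C\log L)}{\log(L/C)},$$
and the right side tends to $2$ as $L\to\infty$. Only finitely many branches are used, so the forward orbit of $X$ is a hyperbolic set of $E$.
\end{proof}

\head{The choice of a singular value}
Let $V\subset M$ be an open set meeting $\Bif$. We claim that $V$ contains a holomorphic disk such that the restricted family, written $(f_\lambda)_{\lambda\in\D}$, has a singular value $v$ with the following properties.
\begin{itemize}
\item[(A)] For some $n\ge0$ and some repelling periodic point $p(\lambda)$, the equation $\xi_n=p$ holds non-persistently at $0$.
\item[(B)] The local degree of $f_\lambda^n$ at $v(\lambda)$ does not depend on $\lambda$.
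\item[(C)] Either $v$ is an asymptotic value, or $v(0)=f_0(c)$ for a critical point $c\notin S(f_0)$.
\end{itemize}

Apply Lemma \ref{hit}(a) to three repelling periodic points, and restrict the family to a disk on which the resulting equation is still non-persistent. By Lemma \ref{hit}(b), the restricted family has an active singular value at the centre $\lambda_0$ of this disk.

For each critical value $v$ fix a critical point $c_v(\lambda)$ above it. Shrink the disk so that each of the finitely many equations $c_v(\lambda)=v'(\lambda)$, with $v'$ a singular value, either holds identically or has no solution other than possibly $\lambda_0$.

Choose $\#S(f)+3$ repelling cycles of $f_{\lambda_0}$ that meet no singular orbit. Shrink the disk again so that they remain repelling, mutually disjoint and disjoint from $S(f_\lambda)$. By the identity theorem, each singular value is mapped persistently into at most one of these cycles. Discard the cycles that arise in this way, and apply Lemma \ref{hit}(a) to points from three of the others. We obtain a parameter $\lambda_1$, necessarily different from $\lambda_0$, at which a singular value is mapped to one of these points, say $p$.

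Among all singular values mapped to $p$ at $\lambda_1$, choose $v$ so that the number $n$ of steps is minimal. Then $f_{\lambda_1}^n$ is locally injective at $v(\lambda_1)$, since otherwise a critical value would reach $p$ sooner. Thus (A) and (B) hold near $\lambda_1$.

If (C) fails, then $v$ is a critical value and $c_v(\lambda_1)$ is a singular value. As $\lambda_1\ne\lambda_0$, we have $c_v\equiv v'$ for a singular value $v'$. Replacing $(v,n)$ by $(v',n+1)$ preserves (A) and (B). No singular value occurs twice in this process, for otherwise the repelling cycle of $p$ would contain a critical point. Hence (C) holds after finitely many replacements. A small disk about $\lambda_1$ has the required properties.

\head{Coordinates for the return map}
Assume (A), (B) and (C), and shrink the parameter disk when necessary. Let $q$ be the period of $p(\lambda)$, let $\rho(\lambda)$ be its multiplier, and put $\rho=\rho(0)$. Choose univalent linearizing maps $\mathcal L_\lambda:\D\to\C$, holomorphic in $\lambda$, with $\mathcal L_\lambda(0)=p(\lambda)$ and
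\begin{equation}\label{lin}
f_\lambda^q(\mathcal L_\lambda(y))=\mathcal L_\lambda(\rho(\lambda)y)\qquad\text{if }|\rho(\lambda)y|<1.
\end{equation}
Put $H_\lambda=\mathcal L_\lambda^{-1}\circ f_\lambda^n$ near $v(0)$. By (A) and (B),
\begin{equation}\label{H}
H_\lambda(v(\lambda)+t)=w(\lambda)+a(\lambda)t^{d_0}(1+O(t)),\qquad w(\lambda)=w_0\lambda^s(1+O(\lambda)),
\end{equation}
where $d_0,s\ge1$ and $a(0)w_0\ne0$.

We now choose a function $P$ as in Lemma \ref{models}, a point $z_*\in\C\setminus S(f_0)$, integers $m_j\ge1$ and $k_j\to\infty$, and numbers $r_j\to\infty$, $\delta_j\to0$ and $\alpha_j\ne0$. We also choose holomorphic functions $T_{j,\lambda}(u)$ of $|\lambda|<\delta_j$ and $|u|<r_j$, injective in $u$. These will satisfy the following conditions as $j\to\infty$.
\begin{itemize}
\item[(i)] $T_{j,\lambda}(u)\to z_*$ and $T_{j,\lambda}'(0)/T_{j,0}'(0)\to1$ uniformly.
\item[(ii)] Uniformly in $\lambda$ and locally uniformly in $u\in\C$,
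$$H_\lambda\circ f_\lambda^{m_j}\circ T_{j,\lambda}(u)=w(\lambda)+\alpha_j\bigl(P(u)+o(1)\bigr).$$
\item[(iii)] $\rho^{k_j}\alpha_j/T_{j,0}'(0)$ has a finite non-zero limit, and $|\rho|^{-k_j/s}=o(\delta_j)$.
\end{itemize}

Suppose first that $v$ is an asymptotic value. Choose $x_j\to\infty$ so that the points $z(x_j)$ of Lemma \ref{access} converge to some $z_*$. Let $T_{j,\lambda}$ and $m_j$ be given by that lemma, and put $r_j=\sqrt{x_j}$ and $\delta_j=\exp(-\sqrt{x_j})$. Then (i) holds. By \eqref{model} and \eqref{H}, condition (ii) holds with
$$P(u)=e^{d_0u},\qquad \alpha_j=a(0)e^{-d_0x_j}.$$
Choose $k_j$ so that $1\le|\rho^{k_j}\alpha_j/T_{j,0}'(0)|<|\rho|$. The derivative bound in \eqref{model} gives
$$|\rho|^{k_j}\ge\frac{e^{d_0x_j}}{|a(0)|\,x_j^{16}}.$$
Hence $k_j\to\infty$, and (iii) holds after passing to a subsequence.

Otherwise let $z_*=c$ be the critical point in (C), and put $c(\lambda)=\psi_\lambda(c)$. Then
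$$H_\lambda(f_\lambda(c(\lambda)+t))=w(\lambda)+a_1(\lambda)t^d(1+O(t)),$$
with $d\ge2$ and $a_1(0)\ne0$. Choose $\eta_j$ with $\eta_j^{d-1}=\rho^{-j}$. Conditions (i)--(iii) hold with
$$T_{j,\lambda}(u)=c(\lambda)+\eta_ju,\qquad P(u)=u^d,\qquad \alpha_j=a_1(0)\eta_j^d,$$
and $m_j=1$, $k_j=r_j=j$, $\delta_j=1/j$.

\head{The limit of the return maps}
The set $\mathcal L_0(\D\setminus\{0\})$ meets $\Jul(f_0)$, because the Julia set is perfect. Lemma \ref{simple} and the implicit function theorem give an integer $l$ and univalent maps $B_\lambda$ near $z_*$, holomorphic in $\lambda$ near $0$, such that
$$f_\lambda^l\circ\mathcal L_\lambda\circ B_\lambda=\mathrm{id},\qquad y_*:=B_0(z_*)\in\D\setminus\{0\}.$$
Put $A_{j,\lambda}=B_\lambda\circ T_{j,\lambda}$ and $\gamma_j=A_{j,0}'(0)$. By (i), we have $A_{j,\lambda}\to y_*$ uniformly, and so $\gamma_j\to0$. Since $A_{j,\lambda}$ is univalent in $D(0,r_j)$, Koebe's theorem and (i) give
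$$A_{j,\lambda}(u)=A_{j,\lambda}(0)+\gamma_j(u+o(1)).$$
Consequently, by Rouch\'e's theorem,
\begin{equation}\label{Ainv}
A_{j,\lambda}^{-1}\bigl(A_{j,\lambda}(0)+\gamma_j\omega\bigr)=\omega+o(1),
\end{equation}
uniformly in $\lambda$ and locally uniformly in $\omega\in\C$. By (iii), the quotient $\rho^{k_j}\alpha_j/\gamma_j$ tends to some $\beta\ne0$.

Next we rescale the parameter. Choose $\sigma_j$ with $\sigma_j^s=\rho^{-k_j}$, and write $\lambda=\sigma_jt$. For bounded $t$ and large $j$ we have $|\lambda|<\delta_j$ by (iii). Also $\rho(\lambda)^{k_j}/\rho^{k_j}\to1$, because $k_j\sigma_j\to0$. Hence
$$\Xi_j(t):=\rho(\lambda)^{k_j}w(\lambda)-A_{j,\lambda}(0)\longrightarrow w_0t^s-y_*$$
locally uniformly in $\C$. The limit has a simple zero. Near this zero, $\Xi_j$ therefore has a bounded holomorphic inverse, defined on a disk about $0$ that does not depend on $j$. Put
$$\lambda_j(\kappa)=\sigma_j\,\Xi_j^{-1}(\gamma_j\kappa).$$
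On each bounded set of $\kappa$, this function is defined and injective for large $j$, and it tends to $0$.

For $\lambda=\lambda_j(\kappa)$, the definition and (ii) give
\begin{align*}
\rho(\lambda)^{k_j}H_\lambda(v(\lambda))&=A_{j,\lambda}(0)+\gamma_j\kappa,\\
\rho(\lambda)^{k_j}H_\lambda\circ f_\lambda^{m_j}\circ T_{j,\lambda}(u)&=A_{j,\lambda}(0)+\gamma_j\bigl(\kappa+\beta P(u)+o(1)\bigr).
\end{align*}
Both right sides tend to $y_*\in\D$, so \eqref{lin} may be applied $k_j$ times. Put $N_j=n+qk_j+l$. Using \eqref{Ainv} and $f_\lambda^l\circ\mathcal L_\lambda\circ A_{j,\lambda}=T_{j,\lambda}$, we obtain
\begin{equation}\label{limit}
\begin{aligned}
R_{j,\kappa}(u)&:=T_{j,\lambda}^{-1}\circ f_\lambda^{N_j+m_j}\circ T_{j,\lambda}(u)\longrightarrow P_\kappa(u),\\
v_j(\kappa)&:=T_{j,\lambda}^{-1}(\xi_{N_j}(\lambda))\longrightarrow\kappa,
\end{aligned}
\end{equation}
locally uniformly in $(\kappa,u)\in\C^2$.

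Fix $\varepsilon>0$ and take $\kappa_0$ from Lemma \ref{models}. Thus $P_\kappa^k(\kappa)-\pi(\kappa)$ has an isolated zero at $\kappa_0$, for some $k$ and some repelling periodic point $\pi(\kappa)$. By \eqref{limit}, the maps $R_{j,\kappa}$ have repelling periodic points $\pi_j(\kappa)$ that tend to $\pi(\kappa)$ uniformly near $\kappa_0$. By Hurwitz's theorem,
$$R_{j,\kappa}^k(v_j(\kappa))-\pi_j(\kappa)$$
has an isolated zero $\kappa_j$, with $\kappa_j\to\kappa_0$. Lemma \ref{hit}(b) shows that $v$ is active at $\lambda_j(\kappa_j)$ in the restricted family, and hence in the original one.

Moreover, $R_{j,\kappa_j}\to P_{\kappa_0}$ locally uniformly. For large $j$, the map $R_{j,\kappa_j}$ therefore has a hyperbolic set of dimension greater than $2-\varepsilon$, and so does $f_{\lambda_j(\kappa_j)}$.

We have shown that the relatively open set
$$\{\lambda\in\Bif:\ \hyp f_\lambda>2-\varepsilon\}$$
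is dense in $\Bif$ for every $\varepsilon>0$. Baire's theorem gives the second assertion of Theorem \ref{main}.

\head{The lower bound}
Let $N=\dim_\C M$, let $V$ meet $\Bif$, and fix $0<t<2$. Choose $\lambda_0\in\Bif\cap V$ such that $f_{\lambda_0}$ has a hyperbolic set $X$ with $\dim X>t$. Take coordinates centred at $\lambda_0$ in which the unit ball lies in $V$ and the motion $h_\lambda$ of $X$ is defined on this ball. Let $r$ be small and put $K=(1+r)/(1-r)$. For $|\lambda|<r$, the map $h_\lambda$ has a $K$-quasiconformal extension.

There are three points $x\in X\setminus S(f_{\lambda_0})$ with $\dim_xX\ge t$. By Lemma \ref{hit}(a), for one of them and some singular value, an equation
\begin{equation}\label{eq}
\xi_n(\lambda)=h_\lambda(x)
\end{equation}
holds non-persistently at a point $\lambda_1$ with $|\lambda_1|<r$. Choose a complex line through $\lambda_1$ on which this solution is isolated. By Hurwitz's theorem, every nearby parallel line contains an isolated solution $\lambda_2$ of \eqref{eq} with $|\lambda_2|<r$.

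On such a line, apply Lemma \ref{transfer} to the motion $h_\lambda\circ h_{\lambda_2}^{-1}$, with $\Omega$ an arbitrarily small disk about $\lambda_2$. The parameters in $\Omega$ with $\xi_n(\lambda)\in h_\lambda(X)$ form a set of dimension at least
$$\dim_{h_{\lambda_2}(x)}h_{\lambda_2}(X)\ge t/K.$$
All of them belong to $\Bif$ by Lemma \ref{hit}(b).

Thus $\Bif\cap V$ meets every line of an open family of parallel complex lines in a set of dimension at least $t/K$. The slicing inequality for Hausdorff measures \cite[Theorem 7.7]{Mat} yields
$$\dim(\Bif\cap V)\ge2N-2+t/K.$$
Letting $r\to0$ and $t\to2$ completes the proof of Theorem \ref{main}.

\head{Proof of Theorem \ref{affine}}
A function in $\Sp$ has at least two singular values in $\hC$, so it has a finite one, $v$. Choose $w\in\C\setminus S(f)$ and a preimage $z_0$ of $w$. Consider the natural family
$$g_a(z)=f\bigl(z_0+a(z-w)\bigr),\qquad a\ne0.$$
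The point $w$ is fixed, with multiplier $af'(z_0)$, and $f'(z_0)\ne0$. The equation $g_a(v)=w$ has arbitrarily large solutions $a$, and they are isolated. By Lemma \ref{hit}(b), the bifurcation locus is not empty, and Theorem \ref{main} applies.

\section{The dimension of the escaping parameters}

We now assume the hypotheses of Theorem \ref{escape}. Fix a parameter and a relatively compact coordinate disk $\D$ centred at it.

\head{The motion of the escaping set}
The following construction is the counterpart, for poles, of Rempe's conjugacy near infinity for entire functions \cite{Re}.

Write $W(R)=\{|z|>R\}\cup\{\infty\}$. Choose $R'$ larger than the moduli of the finite singular values of $f$. Then choose $R$ so that $\varphi_\lambda^{-1}(W(R))\subset W(R')$ and $S(f_\lambda)\cap\C\subset D(0,R)$ for all $\lambda\in\D$. Let $a_j$ be the poles of $f$. Since $\infty$ is not an asymptotic value, the components of $f_\lambda^{-1}(W(R))$ are bounded simply connected domains $U_j(\lambda)$, each containing exactly one pole $\psi_\lambda(a_j)$; see \cite{BK}.

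The set $\psi_\lambda^{-1}(U_j(\lambda))$ lies in the component of $f^{-1}(W(R'))$ containing $a_j$. These components are bounded, and only finitely many meet a given compact set. Hence each $U_j(\lambda)$ is bounded uniformly in $\lambda$, and $U_j(\lambda)\to\infty$ uniformly as $j\to\infty$. Fix $j_0$ such that $U_j(\lambda)\subset W(e^{4\pi}R)$ for $j\ge j_0$. Put $U(\lambda)=\bigcup_{j\ge j_0}U_j(\lambda)$, and let $Y_\lambda$ be the set of points whose whole $f_\lambda$-orbit lies in $U(\lambda)$.

A \emph{chain} over a disk $D\subset\D$ is a sequence $(\theta_k)_{k\ge0}$ of holomorphic functions on $D$ with
$$\theta_k(\lambda)\in U(\lambda),\qquad f_\lambda(\theta_k(\lambda))=\theta_{k+1}(\lambda).$$
We claim that, for $\lambda_1\in D$ and $y\in Y_{\lambda_1}$, there is exactly one chain over $D$ with $\theta_0(\lambda_1)=y$.

Let $f_{\lambda_1}^k(y)=e^{\zeta_k}\in U_{j_k}(\lambda_1)$, and put $\mathbb H=\{\re\zeta>\log R\}$. The covering property gives holomorphic maps $G_k:D\times\mathbb H\to\mathbb H$ such that
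$$\exp G_k(\lambda,\zeta)\in U_{j_k}(\lambda),\qquad f_\lambda(\exp G_k(\lambda,\zeta))=e^\zeta,\qquad G_k(\lambda_1,\zeta_{k+1})=\zeta_k.$$
The image of $G_k(\lambda,\cdot)$ lies in a component of $\exp^{-1}(U_{j_k}(\lambda))$. This component is simply connected and contains no disk of radius greater than $\pi$, so its hyperbolic density is at least $1/(2\pi)$. On it, the hyperbolic density of $\mathbb H$ is at most $1/(4\pi)$. Therefore $G_k(\lambda,\cdot)$ contracts the hyperbolic distance $d_{\mathbb H}$ by a factor of at least $2$.

By Schwarz's lemma, $d_{\mathbb H}(G_k(\lambda,\zeta_{k+1}),\zeta_k)\le d_D(\lambda,\lambda_1)$. Hence the limits
$$\Theta_k(\lambda)=\lim_{n\to\infty}G_k(\lambda,\cdot)\circ\dots\circ G_{n-1}(\lambda,\cdot)(\zeta_n)$$
exist locally uniformly, and $\theta_k=\exp\Theta_k$ is a chain through $y$.

Conversely, a chain through $y$ has logarithms $\widetilde\Theta_k:D\to\mathbb H$ with $\widetilde\Theta_k(\lambda_1)=\zeta_k$. They satisfy $\widetilde\Theta_k=G_k(\lambda,\widetilde\Theta_{k+1})$ by uniqueness of lifts, and $d_{\mathbb H}(\widetilde\Theta_k(\lambda),\zeta_k)\le d_D(\lambda,\lambda_1)$ by Schwarz's lemma. The contraction forces $\widetilde\Theta_k=\Theta_k$. This proves the claim.

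The chains over $\D$ thus define a holomorphic motion $h_\lambda$ of $Y_0$ onto $Y_\lambda$. A chain tends to $\infty$ at one parameter if and only if $j_k\to\infty$, and then it does so uniformly. Every escaping orbit of $f_\lambda$ eventually enters $Y_\lambda$. With $X=Y_0\cap\Esc(f_0)$, we conclude that
\begin{equation}\label{X}
h_\lambda(X)=Y_\lambda\cap\Esc(f_\lambda),\qquad \dim X=\dim\Esc(f_0).
\end{equation}

\head{Persistent escape}
We show that there is no non-empty open set on which $\xi_n\to\infty$ uniformly. Suppose that there is one. Then no $\xi_n$ has an empty domain. Let $M'$ be the set of parameters with a neighbourhood $D$ such that, for some $n$, the functions $\xi_{n+k}$ are defined and tend uniformly to $\infty$ on the part of $D$ where $\xi_n$ is defined. This set is open and non-empty.

It is also closed. Indeed, let the disk $\D$ above be centred at a point of $\overline{M'}$. It contains a smaller disk on which $(\xi_{n+k})_{k\ge0}$ is an escaping chain for some large $n$. By the claim, this chain extends to $\D$. By the identity theorem, its first term agrees with $\xi_n$ wherever $\xi_n$ is defined in $\D$. Hence the centre belongs to $M'$.

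Thus $M'=M$. But $v$ is active somewhere, so Lemma \ref{hit}(a) gives a parameter at which $v$ is mapped to a repelling periodic point. This is a contradiction.

If $v$ were passive at a point of $\E_v$, normality and Hurwitz's theorem would give $\xi_n\to\infty$ uniformly near that point. Hence $v$ is active on $\E_v$.

\head{The upper bound}
Let $0<r<1$ and $K=(1+r)/(1-r)$. By \eqref{X},
$$\E_v\cap D(0,r)=\bigcup_{n\ge0}\{\lambda\in\Omega_n:\ \xi_n(\lambda)\in h_\lambda(X)\},$$
where $\Omega_n$ is the connected open subset of $D(0,r)$ on which $\xi_n$ is defined and finite. Since there is no persistent escape, $\xi_n\not\equiv h_\lambda(x)$ on $\Omega_n$ for every $x\in X$. Lemma \ref{transfer} gives
$$\dim(\E_v\cap D(0,r))\le K\dim\Esc(f_0).$$
Letting $r\to0$, we obtain $\dim_0\E_v\le\dim\Esc(f_0)$.

\head{The lower bound}
Suppose that $v$ is active at $0$. There is nothing to prove if $\dim X=0$. Otherwise let $0<t<\dim X$, and choose three points $x\in X$ with $\dim_xX\ge t$. The corresponding functions $h_\lambda(x)$ avoid $S(f_\lambda)$, and their orbits tend uniformly to $\infty$. By Lemma \ref{hit}(a), for one of them an equation $\xi_n(\lambda)=h_\lambda(x)$ holds non-persistently at a point of $D(0,r)$. Lemma \ref{transfer} and \eqref{X} give
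$$\dim(\E_v\cap D(0,r))\ge t/K.$$
Letting $r\to0$ and $t\to\dim X$, we obtain $\dim_0\E_v\ge\dim\Esc(f_0)$.

The formula for $\dim\E_v$ follows from these local bounds and the countable stability of Hausdorff dimension. This completes the proof of Theorem \ref{escape}.

\end{document}
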